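\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\title{Breaking the $n^{2.5}$ Barrier for\\ All-Pairs Triangle Problems When $\omega=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The dominance, equality and Boolean-$(\min,+)$ products of $n\times n$ matrices can be computed in time $n^{(3+\omega)/2+o(1)}$, where $\omega$ is the matrix multiplication exponent. This bound goes back to Matou\v{s}ek (1991), and neither it nor its refinements go below $n^{2.5}$ if $\omega=2$. We show that $2.5$ is not the right exponent in that case: if $\omega=2$, all three products can be computed in time $O(n^{2.5-10^{-8}})$. The same bound holds for node-weighted all-pairs shortest paths, and $4$-cycles in $m$-edge graphs can be counted polynomially faster than $m^{7/5}$. Thus an $n^{2.5-o(1)}$ lower bound for any of the products would imply $\omega>2$, and $(3+\omega)/2$ is not their exponent for any value of $\omega$.

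Under the general form of the asymptotic rank conjecture, we also count the triangles through every edge in time $O(m^{4/3-10^{-9}})$. That conjecture is therefore incompatible with the Strong Triangle Conjecture. It also puts the $(\max,\min)$ product and all-edge monochromatic triangles below $n^{2.5}$.

The main tool is unconditional: Kronecker products of a constant number of arbitrary matrices are non-rigid, with exponents that do not depend on the size of the factors. This lets a near-optimal matrix multiplication algorithm take advantage of sparse inputs.
\end{abstract}

\section{Introduction}

Many problems ask, for every edge of a weighted tripartite graph, whether the edge lies in a triangle whose weights satisfy a fixed relation \cite{VW10}. The unweighted case is Boolean matrix multiplication, and the negative-triangle case captures all-pairs shortest paths (APSP). Between them lie the ``intermediate'' problems \cite{LPV20}. Three basic ones are the following products of $n\times n$ matrices $A$ and $B$.
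\begin{enumerate}
\item {\bf Dominance product:} $C_{ij}=|\{k: A_{ik}\le B_{kj}\}|$.
\item {\bf Equality product:} $C_{ij}=|\{k: A_{ik}=B_{kj}\}|$.
\item {\bf Boolean-$(\min,+)$ product:} $C_{ij}=\min\{A_{ik}: B_{kj}=1\}$, for a $0/1$ matrix $B$.
\end{enumerate}

Each can be computed in time $n^{(3+\omega)/2+o(1)}$ \cite{Mat91,Cha10}. The critical case is always a graph with parts of sizes $n$, $n$ and $n^{1.5}$, in which each vertex of the large part has degree $\sqrt n$. One can enumerate the two-edge paths through the large part, which takes $n^{2.5}$ steps. One can instead use fast matrix multiplication, but writing down the adjacency matrices already takes $n^{2.5}$ steps. No improvement to $\omega$ changes either count.

Until recently there was good reason to think this barrier was real. Fischer \cite{Fis26a} proved an $n^{2.5-o(1)}$ lower bound for the Boolean-$(\min,+)$ product under the APSP Hypothesis. Sheffield, Vassilevska Williams and Xi \cite{SVX26} asked whether that product reduces to the dominance product, which would transfer the lower bound. They turned an $n^c$-time algorithm for the dominance product into an $n^{(9-2c)/(4-c)}$-time algorithm for the Boolean-$(\min,+)$ product. This is $n^{2.5}$ even at $c=2$, and they showed that a broad class of black-box reductions can do no better.

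Alman and Vassilevska Williams \cite{AV26} have since refuted the APSP Hypothesis. Their algorithm speeds up a thin matrix product in which \emph{one} matrix is large and sparse. The graph above has \emph{two} large sparse sides, so the following question remained.

\begin{center}
{\em Question 1: If $\omega=2$, do these three products still require $n^{2.5-o(1)}$ time?}
\end{center}

We show that they do not. We also treat graphs in which all three sides are sparse, under a stronger algebraic assumption. Our algorithms are not black-box in any sense: they use the linear structure of triangle counts, and they modify the inner workings of a matrix multiplication algorithm.

\section{Main results for fine-grained complexity}

\subsection{Computing ``rotated'' matrix products}

\begin{theorem}\label{thm:products}
If $\omega=2$, then the dominance, equality and Boolean-$(\min,+)$ products can be computed deterministically in time $O(n^{2.5-10^{-8}})$.
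\end{theorem}

The proof only needs $\omega<2+\tau_0$ for some absolute constant $\tau_0>0$. So an $n^{2.5-o(1)}$ lower bound for any one of these products would bound $\omega$ away from $2$.

When $\omega>2$, rectangular matrix multiplication already improves on $(3+\omega)/2$, as in Yuster's algorithm \cite{Yus09}. Theorem~\ref{thm:products} supplies the remaining case.

\begin{corollary}\label{cor:any}
Whatever the value of $\omega$, there is an $\eps>0$ such that the three products can be computed in time $O(n^{(3+\omega)/2-\eps})$.
\end{corollary}

These results have two limits. They do not lower the numerical exponent, about $2.589$, that follows from the matrix multiplication algorithms known today. They also do not give the reduction between the two products that \cite{SVX26} asks for.

\subsection{Computing shortest paths and counting $4$-cycles}

The same barrier appears in graph algorithms. If $\omega=2$, the algorithm of Abboud, Fischer, Jin, Vassilevska Williams and Xi \cite{AFJVX25} for node-weighted APSP has exponent $2.5$. The algorithm of Yuster and Zwick \cite{YZ04} for detecting a directed $4$-cycle takes time $m^{7/5+o(1)}$.

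\begin{theorem}\label{thm:graphs}
Suppose $\omega=2$.
\begin{enumerate}
\item APSP in directed node-weighted graphs without negative cycles can be solved with high probability in time $O(n^{2.5-10^{-8}})$.
\item The $4$-cycles of a directed or undirected $m$-edge graph can be counted deterministically in time $\Ot(m^{7/5-10^{-8}})$.
\end{enumerate}
\end{theorem}

\subsection{Counting triangles in sparse graphs}

Alon, Yuster and Zwick \cite{AYZ97} find a triangle in time $m^{2\omega/(\omega+1)+o(1)}$, which is $m^{4/3+o(1)}$ if $\omega=2$. The Strong Triangle Conjecture \cite{AV14} says that this is optimal.

\begin{center}
{\em Question 2: Could any progress on bilinear algorithms take triangle detection below $m^{4/3}$?}
\end{center}

We use the following standard conjecture.

\begin{definition}
The \emph{asymptotic rank conjecture}, in its general form \cite[Problem 15.5]{BCS97} (see also \cite{KM25}), says the following. For every tensor $\Theta\in\Q^d\otimes\Q^d\otimes\Q^d$ and every $\tau>0$, some Kronecker power $\Theta^{\otimes j}$ with $j\ge1$ has rank at most $d^{j(1+\tau)}$.
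\end{definition}

It implies $\omega=2$. Stating it over $\Q$ loses nothing, since asymptotic rank does not change under field extension.

\begin{theorem}\label{thm:arc}
Assume the asymptotic rank conjecture.
\begin{enumerate}
\item The number of triangles through every edge of an $m$-edge graph can be computed deterministically in time $O(m^{4/3-10^{-9}})$. In particular, the Strong Triangle Conjecture is false.
\item All-edge monochromatic triangle detection, the $(\max,\min)$ product and all-pairs bottleneck paths can be solved deterministically in time $\Ot(n^{2.5-10^{-9}})$.
\end{enumerate}
\end{theorem}

The classical bound for the problems in the second part is again $n^{(3+\omega)/2+o(1)}$ \cite{DP09,VX20}. We do not know whether $\omega=2$ suffices for Theorem~\ref{thm:arc}.

\section{Main results for sparse matrix products}\label{sec:technical}

All of the above follows from faster algorithms for one counting problem.

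\begin{definition}
Let $G$ be a tripartite graph with parts $I,J,K$ and integer edge weights $w$. The \emph{triangle sum} of an edge $uv$ is $\sum_x w(ux)w(vx)$, where $x$ ranges over the common neighbours of $u$ and $v$.
\end{definition}

Edges of weight zero are allowed. If every pair in $I\times J$ is an edge, the triangle sums of these pairs form the product of an $I\times K$ matrix and a $K\times J$ matrix. Throughout, $|K|$ and the absolute values of the weights are at most $n^{O(1)}$.

\begin{theorem}[Two sparse sides]\label{thm:two}
Suppose $\omega=2$. For every $\sigma>0$ there is an $\eps>0$ with the following property. If $|I|,|J|\le n$ and $E$ edges meet $K$, then all triangle sums can be computed deterministically in time
\[O\bigl(|K|\,n^{1-\eps}+(E+n^2)\,n^{\sigma}\bigr).\]
For $\sigma=0.245$ one can take $\eps=6\cdot10^{-8}$.
\end{theorem}

The two large adjacency matrices have $|K|n$ entries each. When $|K|$ is polynomially larger than $n$ and these matrices are polynomially sparse, the running time is polynomially smaller than their size.

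\begin{theorem}[Three sparse sides]\label{thm:three}
Assume the asymptotic rank conjecture. For every $\sigma>0$ there is an $\eps>0$ with the following property. If $|I|,|J|,|K|\le n$ and there are $m$ edges, then all triangle sums can be computed deterministically in time $O(n^{2-\eps}+mn^\sigma)$. For $\sigma=0.245$ one can take $\eps=2\cdot10^{-8}$.
\end{theorem}

Both theorems rest on an unconditional statement about matrix rigidity.

\begin{theorem}\label{thm:rigid}
For every $\eta>0$ there are an integer $h$ and a real $\gamma>0$ such that the following holds for all sufficiently large $r$. Let $g_1,\dots,g_h\in\Q^{r\times r}$ and $R=r^h$. Then
\[g_1\otimes\dots\otimes g_h=S+L,\]
where every column of $S$ has at most $R^\eta$ nonzero entries and $\rank L\le R^{1-\gamma}$. For $\eta=0.072$ one can take $h=50$ and $\gamma=1.4\cdot10^{-6}$.
\end{theorem}

What matters for us is that $\gamma$ does not depend on $r$.

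\section{Technical overview}

\subsection{Proof ideas}

\textbf{Making the encodings sparse.} A bilinear algorithm computes $\tr(ABC)$ by encoding each matrix as a vector, multiplying the three vectors coordinatewise, and summing. The encodings are Kronecker powers of fixed matrices, and they turn sparse inputs into dense vectors. We write each encoding as a sparse matrix plus a low-rank matrix.

To profit from this, the saving in rank must exceed the redundancy of the encoding. If $\omega=2$, the redundancy can be made as small as we like, but only by taking a large base algorithm. Earlier bounds for Kronecker products have a saving that vanishes as the base grows. Theorem~\ref{thm:rigid} has no such loss.

\medskip\noindent\textbf{Why Kronecker products are not rigid.} Write an index of $g_1\otimes\dots\otimes g_h$ as $h$ blocks of digits. Applying $g_1$ to a basis vector spreads it over all values of the first block. We show that, up to low rank, the identity is a short linear combination of permutations that each exchange \emph{almost all} digits of two blocks. Inserting this combination moves the spread to the second block, where applying $g_2$ adds little more. We continue through all $h$ blocks. The final support is only slightly larger than it was after $g_1$.

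\medskip\noindent\textbf{Handling the low-rank parts.} We run the recursion and expand according to the levels at which a low-rank part is used. If an input uses it at few levels, its encoding is sparse, and we only need the other encodings on its support. If an input uses it at many levels, its encoding can be stored in compressed form. When two inputs are compressed and the third is shared by many blocks of $K$, what remains is a batch of smaller dense matrix products. When all three are compressed, what remains is a power of a fixed tensor of smaller dimension. That is the only point where we need more than $\omega=2$.

\subsection{Structure of the paper}

Section~\ref{sec:rigid} proves Theorem~\ref{thm:rigid}, and Section~\ref{sec:encode} applies it to matrix multiplication. Section~\ref{sec:two} proves Theorem~\ref{thm:two} and its consequences. Section~\ref{sec:three} does the same for Theorem~\ref{thm:three}.

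\subsection{Background and related work}

The closest algorithmic work is \cite{AV26}. From it we take the idea that sparse data should touch only a small part of a recursive algorithm, apart from a limited number of shared values. That line of work has brought directed unweighted APSP \cite{Uzn26} and the minimum witness product \cite{MW26} slightly below $n^{2.5}$ unconditionally. It is now known that $\omega\le9/4$ \cite{Ope26a}. The exponent of an $n\times n^k\times n$ product satisfies $\omega(1,k,1)\le1+k+1/(4k)$ for $k\ge1/2$ \cite{Uzn26,ABZ26}, which gives the value $2.589$ above. The $(\max,\min)$ product has an exponent slightly below $21/8$ \cite{MM26}.

Alman and Williams \cite{AW17} proved that the Walsh--Hadamard matrix is not rigid by interpolating the parity function on a window around its typical argument. Lemma~\ref{lem:swap} applies their argument to the eigenvalues of digit exchanges. Alman \cite{Alm21} and Kivva \cite{Kiv21} extended non-rigidity to Kronecker products, with savings that decay with the size of the factors. The binomial expansion in Section~\ref{sec:encode} is in the style of their proofs.

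Cancelling against copies with permuted indices goes back to Pan's trilinear aggregation \cite{Pan78}. Identities related to Lemma~\ref{lem:swap} may well occur in the recent work on hypercliques \cite{ALPPW26,CIMY26,Fis26b} and on the Exponential Time Hypothesis \cite{Ope26b}. We have not compared the proofs, and we claim no priority for that lemma.

Bj\"orklund and Kaski \cite{BK24} and Pratt \cite{Pra24} showed that the asymptotic rank conjecture contradicts the Set Cover Conjecture. Theorem~\ref{thm:arc} is a statement of the same kind for polynomial-time problems. The reductions in Sections~\ref{sec:apps2} and~\ref{sec:apps3} are adaptations of known ones, credited where they are used.

\section{Preliminaries}

We work on the word RAM, and $\Ot$ hides polylogarithmic factors. We write $[n]=\{1,\dots,n\}$, and $H$ is the binary entropy function. The exponent $\omega$ is taken over $\Q$, where it has the same value as over $\mathbb C$ \cite{BCS97}.

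A \emph{bilinear algorithm of rank $R$} for $q\times q$ matrices is a triple $X_1,X_2,X_3\in\Q^{R\times q^2}$ with
\begin{equation}\label{eq:bilinear}
\tr(ABC)=\sum_{p\in[R]}(X_1A)_p\,(X_2B)_p\,(X_3C)_p ,
\end{equation}
where the matrices $A,B,C$ on the right are read as vectors. The powers $X_a^{\otimes\ell}$ form a bilinear algorithm for $q^\ell\times q^\ell$ matrices. Here an entry $(i,j)$ is indexed by the sequence of pairs of base-$q$ digits of $i$ and $j$.

\emph{Yates's algorithm} applies a Kronecker product of $\ell$ constant-size matrices to a vector, one factor at a time. If no factor has more columns than rows, it takes $O(\ell)$ operations per output coordinate.

We will only need to compute a single number.

\begin{lemma}\label{lem:bs}
Let $\Phi=\sum_{ijk}w(ij)w(jk)w(ki)$, summed over the triangles of $G$ and viewed as a polynomial in the weights. Suppose that from the edge list of $G$ we can build, in time $T$, a division-free arithmetic circuit for $\Phi$ whose constants lie in a fixed finite subset of $\Q$. Then all triangle sums can be computed in time $\Ot(T+|E(G)|)$.
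\end{lemma}
\begin{proof}
The triangle sums are the partial derivatives of $\Phi$. The Baur--Strassen construction \cite{BS83} produces in time $O(T)$ a circuit for all of them. Their values are integers of absolute value $n^{O(1)}$. We evaluate the circuit modulo $O(\log n)$ small primes that divide no denominator of a constant, and apply the Chinese remainder theorem.
\end{proof}

In Section~\ref{sec:encode} and the proofs of Theorems~\ref{thm:two} and~\ref{thm:three}, to ``compute'' a quantity means to add gates for it to such a circuit. The positions of possibly nonzero values will depend only on the edge list.

\section{Non-rigidity of Kronecker products}\label{sec:rigid}

Fix an integer $d\ge2$ and a real $0<\rho\le1/2$. Consider vectors indexed by pairs of strings in $[d]^b$. For $U\subseteq[b]$, let $s_U$ be the permutation matrix that exchanges the $i$th digits of the two strings for every $i\in U$.

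\begin{lemma}\label{lem:swap}
There is a rational linear combination $M$ of the matrices $s_U$ with $|U|\ge(1-\rho)b$ such that
\[\rank(\mathrm{Id}-M)\le2e^{-\rho^2b/2}\,d^{2b}.\]
\end{lemma}
\begin{proof}
Regard the space as a tensor product of $b$ copies of $\Q^{d\times d}$. Then $s_{\{i\}}$ is transposition on the $i$th copy. Its eigenvalues are $\pm1$, and the eigenspace for $-1$ makes up a fraction $p=(d-1)/(2d)$ of that copy. Hence
\[Z=\sum_{i\in[b]}\frac{\mathrm{Id}-s_{\{i\}}}{2}\]
is diagonalizable, and its eigenvalue $z$ has multiplicity $d^{2b}\Pr[\mathrm{Bin}(b,p)=z]$. On that eigenspace, $s_{[b]}$ acts as $(-1)^z$.

At most $\rho b+1$ integers $z$ satisfy $|z-pb|\le\rho b/2$. Let $f$ be a polynomial of degree at most $\rho b$ with $f(z)=(-1)^z$ at all of them, and put $M=s_{[b]}f(Z)$. Since $s_Us_V=s_{U\triangle V}$, the matrix $f(Z)$ is a combination of the $s_U$ with $|U|\le\rho b$. So $M$ has the required form.

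The matrix $M$ acts as the identity on every eigenspace with $|z-pb|\le\rho b/2$. By Hoeffding's inequality, the other eigenspaces have total dimension at most $2e^{-\rho^2b/2}d^{2b}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
First let $r=d^b$, so that an index consists of $h$ blocks of $b$ digits. Let $G_j$ apply $g_j$ to block $j$, so that $g_1\otimes\dots\otimes g_h=G_h\cdots G_1$. Let $M_j$ apply the matrix $M$ of Lemma~\ref{lem:swap} to blocks $j$ and $j+1$. Define
\[S=G_hM_{h-1}G_{h-1}\cdots M_2G_2M_1G_1,\qquad L=G_h\cdots G_1-S.\]

To bound the rank of $L$, replace the factors $M_j$ in $S$ by the identity one at a time. Each replacement changes the product by a matrix that has $\mathrm{Id}-M_j$ as a factor. Therefore
\[\rank L\le2he^{-\rho^2b/2}R=2hR^{1-\gamma_0},\qquad\text{where }\gamma_0=\frac{\rho^2}{2h\ln d}.\]

To bound the sparsity of $S$, expand each $M_j$ into its at most $2^{H(\rho)b}$ permutations. Fix one of the resulting products and apply it to a basis vector. A \emph{subcube} is a set of indices in which some digits are fixed and the others are free. We claim that, after $G_j$ is applied, the vector is supported on a subcube with at most $b+(j-1)\rho b$ free digits, including all of block $j$.

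This is clear for $j=1$. The permutation that follows $G_j$ preserves the number of free digits. It also moves at least $(1-\rho)b$ of them into block $j+1$. Applying $G_{j+1}$ therefore frees at most $\rho b$ further digits, which proves the claim.

Each product thus has at most $d^{b+h\rho b}$ nonzero entries per column, and there are at most $2^{H(\rho)bh}$ products. So each column of $S$ has at most $R^{\eta_0}$ nonzero entries, where
\[\eta_0=\frac1h+\rho+\frac{H(\rho)}{\log_2d}.\]

Choose $h,\rho,d$ with $\eta_0<\eta$, and take any $\gamma\in(0,\gamma_0)$. For general $r$, pad the $g_j$ with zeros up to the next power of $d$, decompose, and pass to the submatrix on the original indices. This changes both bounds by constant factors, which the strict inequalities absorb for large $r$. Finally, $h=50$, $\rho=1/32$ and $d=2^{10}$ give $\eta_0<0.0714$ and $\gamma_0>1.408\cdot10^{-6}$.
\end{proof}

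\section{Encoding sparse matrices}\label{sec:encode}

Fix $\eta>0$, let $h$ and $\gamma<1$ be given by Theorem~\ref{thm:rigid}, and fix $0<\theta<1/4$. Then fix a small $\tau>0$. The order is important: $\tau$ may be as small as we wish compared with $\gamma\theta$.

\begin{lemma}\label{lem:base}
If $\omega<2+\tau$, there is a bilinear algorithm $X_1,X_2,X_3$ for $q\times q$ matrices, for some $q$, whose rank $R$ satisfies $\max(q^2,8^{1/\tau})\le R\le q^{2+\tau}$, and such that
\[X_a=S_a+P_aQ_a\qquad(a=1,2,3).\]
Here $S_a$ has at most $R^\eta$ nonzero entries per column, $P_a$ is $R\times R_0$, $Q_a$ is $R_0\times q^2$, and $R_0=\lfloor R^{1-\gamma}\rfloor$.
\end{lemma}
\begin{proof}
For large $q_1$ there is a bilinear algorithm for $q_1\times q_1$ matrices of rank $r=\lfloor q_1^{2+\tau}\rfloor$, with zero rows added if necessary. Take its $h$th Kronecker power, so that $q=q_1^h$ and $R=r^h$. Pad each of the three original matrices to size $r\times r$ with zero columns and apply Theorem~\ref{thm:rigid}. Then delete the extra columns and factor the low-rank part.
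\end{proof}

These matrices are constants from now on. Increasing $n$ by a constant factor, assume $n=q^\ell$. Put $N=R^\ell$, so that
\begin{equation}\label{eq:N}
n^2\le N\le n^{2+\tau}\qquad\text{and}\qquad8^\ell\le N^\tau.
\end{equation}

For $U\subseteq[\ell]$, let $X_a^U$ be the Kronecker product with $P_aQ_a$ at the positions in $U$ and $S_a$ at the other positions. Then
\begin{equation}\label{eq:expand}
X_a^{\otimes\ell}=\sum_{U\subseteq[\ell]}X_a^U.
\end{equation}
Let $t$ be an integer with $\theta\ell\le t\le\theta\ell+O(1)$, so that $N^\theta\le R^t=O(N^\theta)$. Call $U$ \emph{light} if $|U|<t$, and \emph{heavy} otherwise.

\begin{lemma}\label{lem:encode}
Let $A$ be an $n\times n$ matrix that is zero outside a given set of $e$ entries. Let $a\in\{1,2,3\}$ and $U\subseteq[\ell]$.
\begin{enumerate}
\item If $U$ is light, then $X_a^UA$ is zero outside a set of $O(eN^{\eta+\theta})$ coordinates. These coordinates can be listed and computed in time $\Ot(eN^{\eta+\theta})$.
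\item Let $U'\subseteq U$ with $|U'|\le t$. In time $\Ot(eN^\theta+NR^{-\gamma|U'|})$ we can compute a vector $\widehat A$, indexed by $[R_0]^{U'}\times[R]^{[\ell]\setminus U'}$, such that applying $P_a$ to $\widehat A$ at every position of $U'$ gives $X_a^UA$. We call $\widehat A$ the \emph{compression at $U'$}.
\item For any $U$, after $\Ot(eN^{\eta+\theta}+N^{1-\gamma\theta})$ preprocessing, any coordinate of $X_a^UA$ can be computed in time $\Ot(N^\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, a column of $X_a^U$ is a Kronecker product of columns of its factors. It has at most $R^{\eta\ell}R^t=O(N^{\eta+\theta})$ nonzero entries, which we enumerate for each of the $e$ entries of $A$. We merge equal coordinates by sorting.

For the second part, first apply $Q_a$ at the positions of $U'$. We do this entry by entry, at cost $\Ot(R^t)$ for each of the $e$ entries. Store the result in a dense array of length $R_0^{|U'|}q^{2(\ell-|U'|)}$. Then apply the factors of $X_a^U$ at the remaining positions by Yates's algorithm. These factors are $R\times q^2$ with $R\ge q^2$, and the output has length $R_0^{|U'|}R^{\ell-|U'|}\le NR^{-\gamma|U'|}$.

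For the third part, use the first part if $U$ is light. If $U$ is heavy, compute the compression at some $U'\subseteq U$ of size $t$. A coordinate of $X_a^UA$ is then a known linear combination of $R_0^t=O(N^\theta)$ coordinates of $\widehat A$.
\end{proof}

\section{Upper bounds when two sides are sparse}\label{sec:two}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Split $K$ into $D\le|K|/n+1$ blocks of size $n$, padding the last one. Let $A_x$ and $B_x$ be the weight matrices from $I$ to block $x$ and from block $x$ to $J$. Let $C$ be the weight matrix from $J$ to $I$. By Lemma~\ref{lem:bs}, it suffices to compute $\Phi=\sum_x\tr(A_xB_xC)$.

Compute $c=X_3^{\otimes\ell}C$ once, in time $\Ot(N)$. By \eqref{eq:bilinear} and \eqref{eq:expand},
\[\Phi=\sum_{U,V\subseteq[\ell]}\Phi_{U,V},\qquad\Phi_{U,V}=\sum_{x\in[D]}\ \sum_{p\in[R]^\ell}(X_1^UA_x)_p\,(X_2^VB_x)_p\,c_p.\]
We compute each of the $4^\ell\le N^\tau$ terms separately.

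\medskip\noindent\textbf{One of $U,V$ is light.} Say $U$ is light. For each $x$, list the support of $X_1^UA_x$ by part 1 of Lemma~\ref{lem:encode}. Evaluate $X_2^VB_x$ on that support by part 3, and form the sum. Over all $x$, this takes time
\[\Ot\bigl(EN^{\eta+2\theta}+DN^{1-\gamma\theta}\bigr).\]

\noindent\textbf{Both are heavy.} Choose $U'\subseteq U$ and $V'\subseteq V$ of size $t$, and let $W=U'\cup V'$. Compute the compressions $\widehat A_x$ at $U'$ and $\widehat B_x$ at $V'$ for all $x$. This takes time $\Ot(EN^\theta+DN^{1-\gamma\theta})$.

Write $p=(y,z)$ with $y\in[R]^{[\ell]\setminus W}$ and $z\in[R]^W$. Fixing $y$ gives slices $\widehat A_x[y]$ and $\widehat B_x[y]$, each of length
\[\lambda=R_0^tR^{|W|-t}\le R^{|W|}N^{-\gamma\theta}.\]
In particular $\lambda=O(N^{2\theta})$. There are constant vectors $u_z,v_z\in\Q^\lambda$, independent of $x$ and $y$, with
\[(X_1^UA_x)_{(y,z)}=u_z^{\top}\widehat A_x[y],\qquad(X_2^VB_x)_{(y,z)}=v_z^{\top}\widehat B_x[y].\]
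Each entry of $u_z$ or $v_z$ is zero or a product of $t$ entries of $P_1$ or $P_2$, respectively. Since $c$ does not depend on $x$, we obtain
\[\Phi_{U,V}=\sum_{y,z}c_{(y,z)}\,u_z^{\top}\Gamma_yv_z,\qquad\text{where }\Gamma_y=\sum_{x\in[D]}\widehat A_x[y]\,\widehat B_x[y]^{\top}.\]

The matrix $\Gamma_y$ is the product of a $\lambda\times D$ matrix and a $D\times\lambda$ matrix. Using $\lceil D/\lambda\rceil$ square products, we compute it in time $\Ot((D+\lambda)\lambda^{1+\tau})$. There are $N/R^{|W|}$ choices of $y$, and $\lambda N/R^{|W|}\le N^{1-\gamma\theta}$. So all the $\Gamma_y$ together cost $\Ot((D+N^{2\theta})N^{1-\gamma\theta+\tau})$. The final sum has $N$ terms, each costing $\Ot(\lambda^2)$, for a total of $\Ot(N^{1+4\theta})$.

\medskip\noindent\textbf{Total time.} Summing over $U$ and $V$ and using \eqref{eq:N}, the running time is
\[n^{O(\tau)}\cdot\Ot\bigl(|K|\,n^{1-2\gamma\theta}+E\,n^{2\eta+4\theta}+n^{2+8\theta}\bigr),\]
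where the constant in $O(\tau)$ is absolute. Given $\sigma\le1$, take $\eta=\theta=\sigma/10$ and any $\eps<2\gamma\theta$, and then take $\tau$ small enough.

For the explicit bound, take $\eta=0.072$, $\gamma=1.4\cdot10^{-6}$ and $\theta=1/40$. Then $2\eta+4\theta=0.244$, $8\theta=0.2$ and $2\gamma\theta=7\cdot10^{-8}$.
\end{proof}

Only $\omega<2+\tau$ was used, for one fixed $\tau>0$.

\subsection{Interpretation in terms of fine-grained problems}\label{sec:apps2}

In this subsection $\eps=6\cdot10^{-8}$. We first remove the dependence on $|K|$ by the usual split into high and low degrees.

\begin{lemma}\label{lem:degrees}
Suppose $\omega=2$. If $|I|,|J|\le n$ and $E$ edges meet $K$, then all triangle sums can be computed in time $\Ot(En^{(1-\eps)/2}+n^{2.245})$.
\end{lemma}
\begin{proof}
Let $s=n^{(1-\eps)/2}$. For each vertex of $K$ of degree at most $s$, enumerate all pairs of its neighbours. This costs $\Ot(Es)$ in total. At most $E/s$ vertices of $K$ remain. Theorem~\ref{thm:two} handles them in time $O((E/s)n^{1-\eps}+(E+n^2)n^{0.245})$.
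\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
We use the standard reductions \cite{Mat91,Cha10,SVX26}. Assume $n$ is a power of two. A \emph{dyadic interval} of a list is an interval obtained by repeated halving. All edges below have weight $1$.

\emph{Equality.} Let $I$ be the rows of $A$ and $J$ the columns of $B$, with all pairs in $I\times J$ present. Create a vertex $(k,v)\in K$ for every value $v$ in column $k$ of $A$ or row $k$ of $B$. Join it to every $i$ with $A_{ik}=v$ and every $j$ with $B_{kj}=v$. Then $E=2n^2$, and the triangle sum of $ij$ is $C_{ij}$.

\emph{Dominance.} Use the same $I$ and $J$. For each $k$, sort the $2n$ numbers $A_{ik}$ and $B_{kj}$, placing entries of $A$ first in a tie. Create a vertex of $K$ for each dyadic interval of length at least two in this list. Join it to the rows $i$ whose entries are in its left half and the columns $j$ whose entries are in its right half. If $A_{ik}\le B_{kj}$, exactly one interval for this $k$ is joined to both $i$ and $j$, and otherwise none is. So the triangle sum of $ij$ is $C_{ij}$, and $E=O(n^2\log n)$.

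\emph{Boolean-$(\min,+)$.} For later use, let $A$ have $r$ rows. Sort each row. For every pair $(i,j)$ we binary search for the first index $k$, in the order of row $i$, with $B_{kj}=1$. At each of the $\log n$ rounds, every pair has a current dyadic interval of its row.

Let $I$ be the set of indices $k$ and $J$ the set of columns, with $k$ joined to $j$ when $B_{kj}=1$. Create a vertex of $K$ for each row $i$ and each dyadic interval of the current length. Join it to the indices in the left half of the interval, and to every $j$ for which it is the current interval of $(i,j)$. The triangle sum of the latter edge is nonzero exactly when the search should move left. After the last round we check whether the index found has $B_{kj}=1$, and output $\infty$ if not. Each round has $E\le2rn$, so the total time is
\begin{equation}\label{eq:rect}
\Ot\bigl(rn^{1.5-\eps/2}+n^{2.245}\bigr).
\end{equation}

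In all three cases, Lemma~\ref{lem:degrees} gives time $\Ot(n^{2.5-\eps/2})$ for square matrices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
It remains to treat $\omega>2$. In the reductions above, use degree threshold $n^{2-k}$ and multiply the remaining matrices as dense matrices. This takes time $n^{\max(4-k,\,\omega(1,k,1))+o(1)}$.

The function $f(k)=\omega(1,k,1)-k$ is convex and tends to $1$ as $k\to\infty$ \cite{LR83}. Since $f(1)=\omega-1>1$, we have $f(k)<\omega-1$ for every $k>1$. At $k=(5-\omega)/2$, the first exponent equals $(3+\omega)/2$ and the second is strictly smaller. Increasing $k$ slightly makes both smaller than $(3+\omega)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}, part 1]
We follow the multi-level scheme of \cite{AFJVX25}. Give each edge the weight of its head. Let $F$ be the resulting distance matrix for paths of at most one edge, and write $\star$ for the $(\min,+)$ product. Multiplying an $r\times n$ matrix by $F$ on the right needs one Boolean-$(\min,+)$ product with $r$ rows, plus $O(rn)$ additions and comparisons. The same holds, after transposing, for multiplying an $n\times r$ matrix by $F$ on the left.

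Choose $L$ with $2^L=\Theta(n^{1/5})$. Let $V_0$ be the vertex set, and for $1\le i\le L$ let $V_i$ be a random set of $\Ot(n/2^i)$ vertices. Fix a shortest path for each pair. With high probability, every $2^i$ consecutive vertices on each fixed path include a vertex of $V_i$, for every $i$.

Compute $F^{2^L}[V_L,V_L]$ by $2^L$ products with $|V_L|$ rows. Running Floyd--Warshall on this matrix gives $\dist[V_L,V_L]$ in time $\Ot(n^{2.4})$. Now let $i<L$ and $k=2^{i+1}$. A fixed path with more than $k$ edges can be split at its first and last vertices in $V_{i+1}$. Hence $\dist[V_i,V_i]$ is the entrywise minimum of
\[F^k[V_i,V_i]\qquad\text{and}\qquad F^k[V_i,V_{i+1}]\star\dist[V_{i+1},V_{i+1}]\star F^k[V_{i+1},V_i].\]
Pad $\dist[V_{i+1},V_{i+1}]$ with $\infty$ as needed and multiply by $F$ one step at a time. Both expressions then need $O(k)$ Boolean-$(\min,+)$ products with $\Ot(n/k)$ rows. By \eqref{eq:rect}, each level costs $\Ot(n^{2.5-\eps/2}+n^{2.445})$. Level $0$ gives all distances.
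\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}, part 2]
We follow the case analysis of \cite{YZ04}. Treat an undirected edge as two arcs, and remove loops. It suffices to count closed walks of length four. Indeed, those that repeat a vertex number $\sum_v(2e_v^2-e_v)$, where $e_v$ is the number of vertices joined to $v$ in both directions.

Split the vertices into $O(\log m)$ classes by total degree. Count the walks separately for each sequence of classes $V_1,\dots,V_4$, where $V_i$ has degrees $\Theta(m^{x_i})$ and size $O(m^{1-x_i})$. Let $\delta=10^{-8}$, and call $V_i$ \emph{high} if $x_i>2/5-\delta$.

If all four classes are high, dense multiplication takes time $m^{6/5+2\delta+o(1)}$. If two opposite classes are not high, enumerate the two-edge walks through each of them and match endpoints. This takes time $\Ot(m^{7/5-\delta})$.

Otherwise two adjacent classes are high. By symmetry, let them be $V_1$ and $V_2$, with $x_3\ge x_4$ and $V_4$ not high. If $x_3+x_4\le2/5-\delta$, enumerate all walks through $V_2,V_3,V_4,V_1$, starting from the middle edge. This takes time $\Ot(m^{1+x_3+x_4})$.

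In the remaining case $x_3>1/5-\delta/2$. Enumerating the two-edge walks through $V_4$ gives a weighted graph between $V_3$ and $V_1$ with $O(m^{1+x_4})$ edges. We are left with a weighted triangle count with $I=V_1$, $J=V_2$, $K=V_3$ and $n=\Theta(m^{3/5+\delta})$. If $x_3\ge0.21$, dense multiplication takes time $m^{1.39+\delta+o(1)}$. If $x_3<0.21$, then $E=O(m^{1.21})$, and Theorem~\ref{thm:two} takes time
\[O\bigl(m^{4/5+\delta/2+(3/5+\delta)(1-\eps)}+m^{1.36}\bigr).\]
The first exponent is at most $7/5+3\delta/2-3\eps/5<7/5-\delta$.
\end{proof}

\section{Upper bounds when all three sides are sparse}\label{sec:three}

There is now no shared matrix whose cost can be spread over many blocks, so we expand all three encodings.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
The conjecture implies $\omega=2$, so Lemma~\ref{lem:base} applies. Let $\Delta=R_0R^2$, and define a trilinear form on three spaces of dimension $\Delta$ by
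\[\Theta(a,b,c)=\sum_{z\in[R]^3}\bigl((P_1\otimes\mathrm{Id}\otimes\mathrm{Id})a\bigr)_z\,\bigl((\mathrm{Id}\otimes P_2\otimes\mathrm{Id})b\bigr)_z\,\bigl((\mathrm{Id}\otimes\mathrm{Id}\otimes P_3)c\bigr)_z.\]
This tensor does not depend on $n$. By the conjecture, fix $j$ and a decomposition of $\Theta^{\otimes j}$ of rank at most $\Delta^{j(1+\tau)}$. Take the threshold $t$ of Section~\ref{sec:encode} to be a multiple of $3j$, and let $u=t/3$. Applying Yates's algorithm to this decomposition evaluates $\Theta^{\otimes u}$ in time $\Ot(\Delta^{u(1+\tau)})$.

Let $A,B,C$ be the three weight matrices. By \eqref{eq:bilinear} and \eqref{eq:expand}, $\tr(ABC)$ is the sum of the $8^\ell\le N^\tau$ terms
\[\sum_{p\in[R]^\ell}(X_1^UA)_p\,(X_2^VB)_p\,(X_3^WC)_p,\qquad U,V,W\subseteq[\ell].\]

If one of $U,V,W$ is light, list the support of the corresponding vector and evaluate the other two vectors there. By Lemma~\ref{lem:encode}, this takes time $\Ot(mN^{\eta+2\theta}+N^{1-\gamma\theta})$.

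Otherwise all three sets have size at least $3u$. Choose pairwise disjoint subsets $U'\subseteq U$, $V'\subseteq V$ and $W'\subseteq W$ of size $u$. Compute the compressions $\widehat A,\widehat B,\widehat C$ at $U',V',W'$ respectively, in time $\Ot(mN^\theta+N^{1-\gamma\theta/3})$. Group the $3u$ chosen positions into $u$ triples, each with one position from each subset. The term then equals
\[\sum_y\Theta^{\otimes u}\bigl(\widehat A[y],\widehat B[y],\widehat C[y]\bigr),\]
where $y$ ranges over the $N/R^{3u}$ assignments to the other positions. Since $\Delta\le R^{3-\gamma}$, computing this sum takes time
\[\Ot\bigl(NR^{-3u}\Delta^{u(1+\tau)}\bigr)\le\Ot\bigl(N^{1-\gamma\theta/3+\tau}\bigr).\]

By Lemma~\ref{lem:bs}, the total time is $n^{O(\tau)}\cdot\Ot(n^{2-2\gamma\theta/3}+mn^{2\eta+4\theta})$. Choose $\eta$, $\theta$ and $\tau$ as in Section~\ref{sec:two}. The explicit choice gives $2\gamma\theta/3>2.3\cdot10^{-8}$.
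\end{proof}

\subsection{Interpretation in terms of fine-grained problems}\label{sec:apps3}

In this subsection we assume the asymptotic rank conjecture, and put $\eps=2\cdot10^{-8}$ and $\delta=4\cdot10^{-9}$.

\begin{proof}[Proof of Theorem~\ref{thm:arc}, part 1]
As in \cite{AYZ97}, enumerate the triangles that have a vertex of degree at most $m^{1/3-\delta}$, in time $\Ot(m^{4/3-\delta})$. There are $n=O(m^{2/3+\delta})$ other vertices. Apply Theorem~\ref{thm:three} to the tripartite graph formed from three copies of the subgraph they induce. This takes time $O(n^{2-\eps}+mn^{0.245})$, and
\[(2/3+\delta)(2-\eps)\le4/3+2\delta-2\eps/3<4/3-\delta.\qedhere\]
\end{proof}

The second part needs a bound that can be summed over many edge-disjoint graphs.

\begin{lemma}\label{lem:linear}
In an unweighted tripartite graph with $|I|,|J|\le n$ and $m$ edges, the triangles through every edge can be counted in time $\Ot(mn^{1/2-\delta})$.
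\end{lemma}
\begin{proof}
If $m\le n^{1.5}$, use the $\Ot(m^{4/3-\delta})$ bound just proved. If $m\ge n^{1.75}$, use Lemma~\ref{lem:degrees}, noting that $n^{2.245}\le mn^{0.495}$.

In the range between, handle the vertices of $K$ of degree at most $n^{1/2-\delta}$ by enumeration. Split the other vertices of $K$ into $O(m/n^{1.5-\delta})$ blocks of at most $n$ vertices. By Theorem~\ref{thm:three}, each block costs $O(n^{2-\eps}+n^{1.995})$. The total for the blocks is $O(mn^{1/2+\delta-\eps})$, and $\eps\ge2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arc}, part 2]
All-edge monochromatic triangle detection asks which edges of an edge-coloured graph lie in a triangle of one colour. Apply Lemma~\ref{lem:linear} to the tripartite version of each colour class. The classes have $O(n^2)$ edges in total, so the time is $\Ot(n^{2.5-\delta})$.

For the $(\max,\min)$ product we use a prefix decomposition, as in \cite{VX20}. After reversing the order, we must compute $\min_k\max(A_{ik},B_{kj})$. Replace the entries by their ranks, written with a fixed number $O(\log n)$ of bits. By parallel binary search, it suffices to decide, for given thresholds $T_{ij}$, whether some $k$ has $A_{ik}<T_{ij}$ and $B_{kj}<T_{ij}$.

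We have $x<y$ exactly when there is a string $v$ such that $x$ begins with $v0$ and $y$ begins with $v1$. Try all $O(\log^2n)$ pairs $(\ell_1,\ell_2)$ of lengths of this string for the two inequalities. By symmetry assume $\ell_1\le\ell_2$. For each string $v$ of length $\ell_1$, form a graph whose parts are the rows $i$, the indices $k$, and the pairs $(j,v')$, where $v'$ has length $\ell_2$ and extends $v$. Its edges are as follows.
\begin{itemize}
\item Join $i$ to $k$ if $A_{ik}$ begins with $v0$.
\item Join $k$ to $(j,v')$ if $B_{kj}$ begins with $v'0$.
\item Join $i$ to $(j,v')$ if $T_{ij}$ begins with both $v1$ and $v'1$.
\end{itemize}
The answer for $(i,j)$ is yes exactly when an edge of the third kind for $(i,j)$ lies in a triangle, for some pair of lengths. For fixed lengths, each matrix entry gives at most one edge over all $v$. We create only the graphs and vertices that have an edge. Lemma~\ref{lem:linear} therefore gives total time $\Ot(n^{2.5-\delta})$.

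All-pairs bottleneck paths follow from $O(\log n)$ such products by repeated squaring.
\end{proof}

\begin{thebibliography}{AFJVX25}\small
\bibitem[ABZ26]{ABZ26} A. Amanov, M. van den Berg, J. Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054.
\bibitem[AFJVX25]{AFJVX25} A. Abboud, N. Fischer, C. Jin, V. Vassilevska Williams, Z. Xi. All-pairs shortest paths with few weights per node. STOC 2025.
\bibitem[Alm21]{Alm21} J. Alman. Kronecker products, low-depth circuits, and matrix rigidity. STOC 2021.
\bibitem[ALPPW26]{ALPPW26} J. Alman, B. Li, N. Pant, K. Pratt, R. Williams. Finding hypercliques faster than brute force. arXiv:2611.05082.
\bibitem[AV14]{AV14} A. Abboud, V. Vassilevska Williams. Popular conjectures imply strong lower bounds for dynamic problems. FOCS 2014.
\bibitem[AV26]{AV26} J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
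\bibitem[AW17]{AW17} J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
\bibitem[AYZ97]{AYZ97} N. Alon, R. Yuster, U. Zwick. Finding and counting given length cycles. Algorithmica 17, 1997.
\bibitem[BCS97]{BCS97} P. B\"urgisser, M. Clausen, M. A. Shokrollahi. Algebraic Complexity Theory. Springer, 1997.
\bibitem[BK24]{BK24} A. Bj\"orklund, P. Kaski. The asymptotic rank conjecture and the set cover conjecture are not both true. STOC 2024.
\bibitem[BS83]{BS83} W. Baur, V. Strassen. The complexity of partial derivatives. Theoret. Comput. Sci. 22, 1983.
\bibitem[Cha10]{Cha10} T. M. Chan. More algorithms for all-pairs shortest paths in weighted graphs. SIAM J. Comput. 39, 2010.
\bibitem[CIMY26]{CIMY26} T. M. Chan, R. Itakura, Z. Ma, Y. Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813.
\bibitem[DP09]{DP09} R. Duan, S. Pettie. Fast algorithms for (max, min)-matrix multiplication and bottleneck shortest paths. SODA 2009.
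\bibitem[Fis26a]{Fis26a} N. Fischer. Universe reduction for APSP: equivalence of three fine-grained hypotheses. arXiv:2603.27736.
\bibitem[Fis26b]{Fis26b} N. Fischer. The hyperclique hypothesis is false. arXiv:2611.03880.
\bibitem[Kiv21]{Kiv21} B. Kivva. Improved upper bounds for the rigidity of Kronecker products. MFCS 2021.
\bibitem[KM25]{KM25} P. Kaski, M. Micha{\l}ek. A universal sequence of tensors for the asymptotic rank conjecture. ITCS 2025.
\bibitem[LPV20]{LPV20} A. Lincoln, A. Polak, V. Vassilevska Williams. Monochromatic triangles, intermediate matrix products, and convolutions. ITCS 2020.
\bibitem[LR83]{LR83} G. Lotti, F. Romani. On the asymptotic complexity of rectangular matrix multiplication. Theoret. Comput. Sci. 23, 1983.
\bibitem[Mat91]{Mat91} J. Matou\v{s}ek. Computing dominances in $E^n$. Inform. Process. Lett. 38, 1991.
\bibitem[MM26]{MM26} Faster min max matrix multiplication. arXiv:2612.21213.
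\bibitem[MW26]{MW26} Subquadratic time matrix multiplication data structures beyond the dual exponent, with applications. arXiv:2612.46974.
\bibitem[Ope26a]{Ope26a} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
\bibitem[Ope26b]{Ope26b} OpenAI. The exponential time hypothesis is false. Preprint, 2026.
\bibitem[Pan78]{Pan78} V. Ya. Pan. Strassen's algorithm is not optimal. FOCS 1978.
\bibitem[Pra24]{Pra24} K. Pratt. A stronger connection between the asymptotic rank conjecture and the set cover conjecture. STOC 2024.
\bibitem[SVX26]{SVX26} N. Sheffield, V. Vassilevska Williams, Z. Xi. The limits of black-box reductions for all-pairs triangle detection. arXiv:2608.19092.
\bibitem[Uzn26]{Uzn26} P. Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494.
\bibitem[VW10]{VW10} V. Vassilevska Williams, R. Williams. Subcubic equivalences between path, matrix and triangle problems. FOCS 2010.
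\bibitem[VX20]{VX20} V. Vassilevska Williams, Y. Xu. Monochromatic triangles, triangle listing and APSP. FOCS 2020.
\bibitem[Yus09]{Yus09} R. Yuster. Efficient algorithms on sets of permutations, dominance, and real-weighted APSP. SODA 2009.
\bibitem[YZ04]{YZ04} R. Yuster, U. Zwick. Detecting short directed cycles using rectangular matrix multiplication and dynamic programming. SODA 2004.
\end{thebibliography}

\end{document}
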